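\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{Exponential convergence of random Steiner symmetrizations\\ without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the speed at which Steiner symmetrizations in independent uniform directions drive a function on $\R^n$ to its symmetric decreasing rearrangement. Without convexity only power-law rates have been available, and Burchard and Fortier asked whether the convergence is exponential and how its rate depends on the dimension. We answer both questions. For nonnegative $1$-Lipschitz functions supported in the unit ball, the worst expected uniform error after $k$ steps lies between $\frac12e^{-2k/n}$ and $Ce^{-ck/n}$, with universal constants. As a consequence, the inradius and outradius of every compact set of positive volume converge exponentially fast. For measurable sets we also find the exact contraction factor of the excess moment of inertia. The proof treats symmetrization as a stochastic slicing-and-matching scheme and uses a supermartingale whose weights steepen over time.
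\end{abstract}

\section{Introduction}

Symmetrization is a basic tool in geometry and analysis, since it reduces extremal problems in $\R^n$ to problems on a line. Its applications include the isoperimetric and Brunn--Minkowski inequalities and the rearrangement inequalities for convolutions and Dirichlet integrals \cite{LL}.

Fix a direction $\theta\in S^{n-1}$, $n\ge2$. For a set $A\subset\R^n$ and $y\in\theta^\perp$, let $A_y=\{t\in\R: y+t\theta\in A\}$ be the fiber of $A$ over $y$, and let $|A_y|$ be its length. Steiner symmetrization replaces every fiber by a centered interval:
\begin{equation}\label{eq:steiner}
S_\theta A=\{y+t\theta:\ y\in\theta^\perp,\ |t|<|A_y|/2\}.
\end{equation}
A function $f\geq0$ is symmetrized through its level sets, $\{S_\theta f>a\}=S_\theta\{f>a\}$ for $a\ge0$. By changing the direction repeatedly, one approximates the centered open ball $A^*$ with the volume of $A$, or the symmetric decreasing rearrangement $f^*$, which is defined by $\{f^*>a\}=\{f>a\}^*$. We are interested in the speed of this approximation.

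\subsection{Convex bodies and iterative rounding schemes}

Most quantitative results concern convex bodies. Klartag and Milman \cite{KM} showed that $3n$ suitable symmetrizations bring a convex body within a universal factor of a ball. Klartag \cite{Klartag} proved that $Cn^4\log^2(1/\eps)$ symmetrizations achieve the factor $1\pm\eps$, and Bianchi and Gronchi \cite{BG} gave lower bounds. Florentin and Segal \cite{FS} obtained a direct estimate for the volume of the symmetric difference. Recently, Ulivelli \cite{Ulivelli} showed that iterated symmetrals of a convex body always converge in shape.

Klartag's argument compares Steiner symmetrization with Minkowski symmetrization, which acts linearly on support functions. A support function sees only the convex hull of a set, so a different approach is needed for general sets and functions.

\subsection{Stochastic rounding schemes}

Let $\theta_1,\theta_2,\dots$ be i.i.d.\ samples from the uniform probability measure $u$ on $S^{n-1}$. We study the scheme
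\begin{equation}\label{eq:scheme}
A_k=S_{\theta_k}A_{k-1},\qquad f_k=S_{\theta_k}f_{k-1},\qquad k\ge1,
\end{equation}
started at $A_0=A$ or $f_0=f$. Almost sure (a.s.) convergence was proved by Mani-Levitska \cite{Mani} for convex bodies, and by Van Schaftingen \cite{VS} and Vol\v{c}i\v{c} \cite{Volcic} for general sets and functions; see \cite{KS} for generalized Steiner processes. For convex bodies, Coupier and Davydov \cite{CD} obtained the a.s.\ rate $e^{-c_n\sqrt k}$.

Without convexity, the best rates we know of are due to Burchard and Fortier \cite{BF}. If $f$ is $L$-Lipschitz and supported in the centered ball of radius $R$, they prove
\begin{equation}\label{eq:BF}
\E\|f_k-f^*\|_\infty\le C\,RL\,k^{-1/(n+1)}.
\end{equation}
This guarantees an error $\eps RL$ after about $(C/\eps)^{n+1}$ steps. They obtain power laws for sets as well, and Burchard and Chambers \cite{BC} combined these with a perimeter estimate for symmetrized compact sets. In \cite[Section 3]{BF} the following questions are left open: Is the convergence of \eqref{eq:scheme} exponential? How does the rate depend on the dimension? Do Klartag's estimates extend to non-convex sets?

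\subsection{Main contribution}

We answer these three questions. Below, $B$ is the closed unit ball and $c,C>0$ are universal constants.

\begin{theorem}[Summary of Theorems \ref{thm:moment} and \ref{thm:main} and Corollary \ref{cor:compact}; informal version]\label{thm:intro}
For the scheme \eqref{eq:scheme} the following hold.
\begin{enumerate}
\item With the supremum taken over all $L$-Lipschitz functions $f\ge0$ supported in $RB$,
\[
\tfrac12RL\,e^{-2k/n}\le\sup_f\E\|f_k-f^*\|_\infty\le C\,RL\,e^{-ck/n},\qquad k\ge0.
\]
\item Every compact set $K\subset RB$ with the volume of $B$ lies between $(1-\eps)B$ and $(1+\eps)B$ after $Cn\log(nR^n/\eps)$ steps, with probability at least $1-2\eps$.
\item For every bounded measurable set, one step multiplies the expected excess moment of inertia by at most $1-1/n$. This factor is optimal.
\end{enumerate}
\end{theorem}

Part 1 shows that for small $\eps$, the number of steps needed for an expected error $\eps RL$ is of exact order $n\log(1/\eps)$. Part 2 requires no regularity of $K$. For fixed $R$ it uses $O(n^2+n\log(1/\eps))$ steps, fewer than the bound proved in \cite{Klartag} for convex bodies.

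\subsection{Relation to slice-matching schemes}

Our starting point is the work of Li, Moosm\"uller and Wang \cite{LMW} on a stochastic variant of the scheme of \cite{Pitie}. There, a measure is moved along random directions by one-dimensional optimal transport maps, which are explicit in terms of cumulative distribution functions (CDFs). Building on \cite{Backhoff}, they read this iteration as a stochastic gradient descent, average the one-step decrease over the direction, and conclude with a supermartingale argument. The limit is identified by assuming compactness and uniqueness of the critical point.

We apply the same plan to \eqref{eq:scheme}, where fibers are matched in place of marginals. Averaging the CDF formula over the direction produces the Newton kernel $\|x-x'\|^{2-n}$. Two sharp inequalities for this kernel, due to Riesz and Lieb, then replace the assumptions of \cite{LMW} and give rates.

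Radial moments already serve as Lyapunov functions in \cite{Volcic,BF}; in \cite{BF} their expected decrease is estimated by comparison with polarizations. Part 3 of Theorem \ref{thm:intro} has an analog in the entropy contraction of the hit-and-run sampler \cite{ALZ}. On its own, part 3 would lead to about $n^2\log(1/\eps)$ steps in the uniform norm, because an error of size $\eps$ may occupy a relative volume of only $\eps^n$. We remove the extra factor $n$ by letting the Lyapunov function steepen along the iteration. This is modeled on Gross's use of a time-dependent exponent to prove hypercontractivity \cite{Gross}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects facts on symmetrization and on the Newton kernel. Section \ref{sec:maps} describes a symmetrization step through one-dimensional matching maps. Section \ref{sec:conv} contains the descent interpretation, the supermartingale argument and the main result, followed by its corollary for compact sets and an example showing sharpness. The key lemmas are proved in Appendix \ref{app:key}, and a smoothing estimate for compact sets in Appendix \ref{app:other}.

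\section{Preliminaries}\label{sec:prelim}

\subsection{Symmetrization preliminaries}

All sets that we symmetrize are bounded Borel sets. We write $|A|$ for Lebesgue measure and $v(A)=|A|/|B|$ for relative volume in $\R^n$. The letters $c,C$ denote positive universal constants, which may change from line to line. In one-step estimates, $\E$ is the expectation over $\theta\sim u$.

For a compact set $K$ it is customary to use the variant
\[
\bar S_\theta K=\{y+t\theta:\ K_y\neq\emptyset,\ |t|\le|K_y|/2\}.
\]
We use the following classical properties; see \cite[Section 2]{BF} and \cite[Chapter 3]{LL}.

\begin{lemma}\label{lem:basic}
Let $\theta\in S^{n-1}$ and $r,\delta>0$.
\begin{enumerate}
\item $S_\theta$ preserves volume, inclusions and openness, commutes with dilations, and fixes centered open balls. In particular, it does not increase $v(A\setminus rB)$ or $v(rB\setminus A)$.
\item If $A$ is open, then $S_\theta A+\delta B\subset S_\theta(A+\delta B)$.
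\item If $f\ge0$ is $L$-Lipschitz with compact support, then so are $S_\theta f$ and $f^*$.
\item If $K$ is compact, then $\bar S_\theta K$ is compact, contains $S_\theta K$, and differs from it by a null set. If $K\subset A$ with $A$ open, then $\bar S_\theta K\subset S_\theta A$.
\end{enumerate}
\end{lemma}

\subsection{The Newton kernel}

The Riesz rearrangement inequality \cite[Theorem 3.7]{LL} gives
\begin{equation}\label{eq:riesz}
\iint_{A\times A}\|x-x'\|^{2-n}\,dx\,dx'\le\iint_{A^*\times A^*}\|x-x'\|^{2-n}\,dx\,dx'.
\end{equation}
For $n=2$ both sides equal $|A|^2$. On the sphere we need the kernel
\[
Q(\xi,\xi')=\|\xi-e^{-1/n}\xi'\|^{2-n},\qquad\xi,\xi'\in S^{n-1}.
\]
We write $Q$ also for the corresponding integral operator. Norms and inner products of functions on $S^{n-1}$ refer to $u$.

\begin{lemma}\label{lem:Q}
The operator $Q$ is symmetric and $Q1=1$. Every $g\in L^2(u)$ satisfies
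\[
\langle g,Qg\rangle\le\big(\|g\|_1^2\big)^{\frac1{n-1}}\big(\|g\|_2^2\big)^{\frac{n-2}{n-1}}\le\|g\|_2^2 .
\]
\end{lemma}

\begin{proof}
For $n=2$ the kernel equals $1$ and the claim is clear. Let $n\ge3$ and $0<\lambda\le1$. The symmetric kernel $\|\xi-\lambda\xi'\|^{2-n}$ acts on spherical harmonics of degree $j$ as multiplication by $\lambda^j\frac{n-2}{n-2+2j}$; see \cite[Chapter IV]{SW}. Hence $Q1=1$, and the quadratic form of $Q$ is at most that of the kernel with $\lambda=1$.

Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb} (see \cite{Beckner} for the spherical form) states that constants maximize the latter form among functions of given $L^p$ norm, where $p=2(n-1)/n$. That is,
\[
\iint g(\xi)g(\xi')\|\xi-\xi'\|^{2-n}\,du(\xi)\,du(\xi')\le\|g\|_p^2.
\]
H\"older's inequality gives $\|g\|_p\le\|g\|_1^{1/(n-1)}\|g\|_2^{(n-2)/(n-1)}$.
\end{proof}

\section{Fiber-matching maps}\label{sec:maps}

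On each line, \eqref{eq:steiner} is realized by a one-dimensional optimal transport map. We use two versions of it.

\begin{definition}
Given $A$, $\theta$ and $y\in\theta^\perp$, the \emph{fiber-matching map} and the \emph{folded fiber-matching map} are
\[
T_y(t)=|A_y\cap(-\infty,t]|-\tfrac12|A_y|,\qquad M_y(t)=\tfrac12\big|A_y\cap[-|t|,|t|]\big| .
\]
\end{definition}

\begin{remark}\label{rem:maps}
Both maps are CDFs up to normalization, which gives the following properties.
\begin{enumerate}
\item $T_y$ is $1$-Lipschitz and pushes Lebesgue measure on $A_y$ forward to Lebesgue measure on $(S_\theta A)_y$. Therefore
\[
\tfrac13|A_y|^3=\iint_{A_y\times A_y}|T_y(t)-T_y(t')|\,dt\,dt'\le\iint_{A_y\times A_y}|t-t'|\,dt\,dt',
\]
with equality if $A_y$ is an interval.
\item $M_y$ matches the distributions of $|t|$ on the two fibers. For every even continuous $w$,
\[
\int_{(S_\theta A)_y}w(t)\,dt=\int_{A_y}w(M_y(t))\,dt.
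\]
Moreover, $|t|-M_y(t)=\frac12\big|[-|t|,|t|]\setminus A_y\big|\ge0$.
\end{enumerate}
\end{remark}

The Newton kernel appears when we average over the direction. The next identity is the one behind the classical chord power integrals of convex bodies \cite[Section 8.6]{SchW}.

\begin{lemma}\label{lem:average}
For every Borel function $G\ge0$ on $\R^n\times\R^n$,
\[
\E\int_{\theta^\perp}\iint_{\R^2}G(y+t\theta,y+t'\theta)\,|t-t'|\,dt\,dt'\,dy=\frac{2}{n|B|}\iint G(x,x')\,\|x-x'\|^{2-n}\,dx\,dx'.
\]
\end{lemma}

\begin{proof}
The left side equals $2\int_{\R^n}\E\int_0^\infty G(x,x+r\theta)\,r\,dr\,dx$. In polar coordinates $x'=x+r\theta$ we have $dx'=n|B|\,r^{n-1}\,dr\,du(\theta)$.
\end{proof}

\subsection{Radial profiles along the iteration}

We keep track of the mass of $A$ outside $B$ (sign $+$) and of the holes of $A$ inside $B$ (sign $-$). No condition on $v(A)$ is imposed here. Write $x=e^{\pm s/n}\xi$ with $s\geq0$ and $\xi\in S^{n-1}$, and call $s$ the \emph{depth} of $x$. Then $dx/|B|=e^{\pm s}\,ds\,du(\xi)$.

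\begin{definition}
The \emph{profile} and the \emph{tail} of $A$ are
\[
b_A^\pm(s)=u\{\xi:\ e^{\pm s/n}\xi\in A\triangle B\},\qquad F_A^\pm(s)=\int_s^\infty e^{\pm s'}b_A^\pm(s')\,ds'.
\]
The expected decrease of the tail is $\Delta_A^\pm(s)=F_A^\pm(s)-\E F_{S_\theta A}^\pm(s)$.
\end{definition}

Thus $F_A^+(s)=v(A\setminus e^{s/n}B)$ and $F_A^-(s)=v(e^{-s/n}B\setminus A)$. By Lemma \ref{lem:basic}, tails never increase under symmetrization, so $\Delta_A^\pm\geq0$. For a nondecreasing $C^1$ weight $W$ with $W(0)=1$, let
\begin{equation}\label{eq:Psi}
\Psi_W^\pm(A)=\int_0^\infty W(s)\,e^{\pm s}b_A^\pm(s)\,ds=F_A^\pm(0)+\int_0^\infty W'(s)F_A^\pm(s)\,ds.
\end{equation}
This functional never increases either. When it is finite,
\begin{equation}\label{eq:drop}
\Psi_W^\pm(A)-\E\Psi_W^\pm(S_\theta A)\ge\int_0^\infty W'(s)\Delta_A^\pm(s)\,ds.
\end{equation}

\section{Convergence of the stochastic iterative scheme}\label{sec:conv}

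We first control the bulk of a set through its moment of inertia. We then control its tails, and finally pass from level sets to functions.

\subsection{Stochastic gradient descent interpretation}

For $v(A)=1$, the \emph{excess moment of inertia} is
\[
H(A)=\frac1{|B|}\Big(\int_A\|x\|^2dx-\int_B\|x\|^2dx\Big)=\frac1{|B|}\int_{A\triangle B}\big|\|x\|^2-1\big|\,dx.
\]
Viewed as a functional of the uniform measure on $A$, $H/2$ has Wasserstein gradient $x\mapsto x$. If $A$ is convex, then $T_y(t)=t-m(y)$, where $m(y)$ is the midpoint of $A_y$. The field $m(y)\theta$ is the $L^2(A)$-projection of this gradient onto the volume-preserving shears parallel to $\theta$. Hence \eqref{eq:scheme} is a projected stochastic gradient descent for $H/2$ with step size one. The corresponding descent inequality does not need convexity.

\begin{theorem}\label{thm:moment}
Let $A\subset RB$ be a Borel set with $v(A)=1$. Then for all $k\ge0$,
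\[
\E H(A_k)\le\Big(1-\frac1n\Big)^kH(A),\qquad\E\big[v(A_k\triangle B)^2\big]\le4nR^2\Big(1-\frac1n\Big)^k.
\]
\end{theorem}

\begin{proof}
Symmetrization changes only the component along $\theta$, so
\[
\int_{S_\theta A}\|x\|^2dx=\int_A\big(\|x\|^2-(x\cdot\theta)^2\big)dx+\frac1{12}\int_{\theta^\perp}|A_y|^3\,dy.
\]
We take expectations and use $\E(x\cdot\theta)^2=\|x\|^2/n$, Remark \ref{rem:maps}(1) and Lemma \ref{lem:average}. This gives
\[
\E\int_{S_\theta A}\|x\|^2dx\le\Big(1-\frac1n\Big)\int_A\|x\|^2dx+\frac1{2n|B|}\iint_{A\times A}\|x-x'\|^{2-n}\,dx\,dx'.
\]
For $A=B$ this is an equality, and its left side is $\int_B\|x\|^2dx$. Subtracting that equality and using \eqref{eq:riesz}, we obtain $\E H(S_\theta A)\le(1-1/n)H(A)$. The first claim follows because $\theta_k$ is independent of $A_{k-1}$.

For the second claim, let $a=v(B\setminus A)=\frac12v(A\triangle B)$. Among subsets of $B$ of relative volume $a$, the integral of $1-\|x\|^2$ is smallest on the outer shell. Hence
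\[
H(A)\ge\int_0^a\big(1-(1-z)^{2/n}\big)dz\ge\int_0^a\frac{2z}{n}\,dz=\frac{a^2}{n}.
\]
We apply this to $A_k$ and use $H(A)\le R^2$.
\end{proof}

For later use we record that, for $v(A)=1$ and $r>1$,
\begin{equation}\label{eq:Hcontrols}
v(B\setminus A)^2\le nH(A),\qquad v(A\setminus rB)\le\frac{H(A)}{r^2-1}.
\end{equation}

\subsection{A supermartingale with moving weights}

For $q>0$ and $0<\eta\le\frac12$, define
\begin{align*}
\Phi_q^+(A)&=\frac1{|B|}\int_{A\setminus B}\big(1+q(\|x\|-1)\big)^n\,dx,\\
\Phi_q^-(A)&=\frac1{|B|}\int_{B\setminus A}\big(1+q(\|x\|^{-1}-1)\big)^n\,\|x\|^{-n}\,dx,\\
\Theta_\eta(A)&=\int_0^\infty e^{-\eta s}\,b_A^-(s)\,ds.
\end{align*}
All three are of the form \eqref{eq:Psi}, so they do not increase under symmetrization. The functionals $\Phi_q^\pm$ increase with $q$. The first key lemma says that the expected decrease in one step pays for multiplying $q$ by $e^{c/n}$.

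\begin{lemma}\label{lem:moving}
There are universal constants $\kappa\in(0,1)$ and $C$ with the following property. Let $q>0$ and $\tilde q=qe^{\kappa/n}$. If $(2+\tilde q)\,\Phi_q^\pm(A)\le\kappa$, then
\[
\E\,\Phi_{\tilde q}^\pm(S_\theta A)\le\Phi_q^\pm(A)+\frac CnF_A^\pm(0).
\]
\end{lemma}

Holes far inside $B$ have tiny volume but may contribute a great deal to $\Phi_q^-$. The second key lemma shows that they drift outwards.

\begin{lemma}\label{lem:drift}
For $0<\eta\le\frac12$ we have $\E\,\Theta_\eta(S_\theta A)\le\big(1-\frac{\eta}{1200}\big)\Theta_\eta(A)+v(B\setminus A)$. Consequently,
\[
\E\,\Theta_\eta(A_k)\le\eta^{-1}\big(e^{-\eta k/1200}+1200\,v(B\setminus A)\big).
\]
\end{lemma}

Both lemmas are proved in Appendix \ref{app:key}. Iterating the first one turns a bound for a flat weight into a bound for a steep weight.

\begin{proposition}\label{prop:amplify}
Fix a sign, a set $A$, and $0<\alpha\le\frac12$. With probability at least $1-C\alpha^{-2}\Phi_\alpha^\pm(A)$,
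\[
\Phi_{1/\alpha}^\pm(A_k)\le1\qquad\text{for all }k\ge Cn\log(1/\alpha).
\]
\end{proposition}

\begin{proof}
We may assume $\Phi_\alpha^\pm(A)<\infty$. Put
\[
q_k=\alpha e^{\kappa k/n},\qquad Z_k=\Phi_{q_k}^\pm(A_k),\qquad m=\lceil2n\kappa^{-1}\log(1/\alpha)\rceil.
\]
Then $1/\alpha\le q_m\le2/\alpha$, so $2+q_k\le3/\alpha$ for $k\le m$. Let $\nu$ be the first $k\le m$ with $Z_k>\kappa\alpha/3$, and let $\nu=m$ if there is none.

For $k<\nu$, Lemma \ref{lem:moving} applies to $A_k$ and $q_k$. Moreover, $F_{A_k}^\pm(0)\le F_A^\pm(0)\le Z_0$. Therefore $Z_{k\wedge\nu}-\frac Cn(k\wedge\nu)Z_0$ is a supermartingale for the filtration generated by the directions, and
\[
\E Z_\nu\le(1+Cm/n)Z_0\le C\alpha^{-1}Z_0.
\]
By Markov's inequality, $Z_\nu\le\kappa\alpha/3$ outside an event of probability at most $C\alpha^{-2}Z_0$. In that case $\nu=m$ and $\Phi_{1/\alpha}^\pm(A_m)\le Z_m\le1$. This bound persists for all $k\ge m$.
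\end{proof}

We now combine the bulk and tail estimates. In the next statement, $(A+3\delta B)_k$ is the $k$th iterate of $A+3\delta B$ along the same directions as $A_k$.

\begin{proposition}\label{prop:level}
There are universal constants $C$ and $\delta_0\in(0,1)$ with the following property. Let $0<\delta\le\delta_0$, let $A\subset\delta^{-1}B$ be open with $v(A)=1$, and let $k\ge Cn\log(1/\delta)$. Then with probability at least $1-\delta^2$,
\[
\text{\rm(a)}\quad v\big(A_k\setminus(1+3\delta)B\big)<\delta^n,\qquad\qquad\text{\rm(b)}\quad(1-2\delta)B\subset(A+3\delta B)_k .
\]
\end{proposition}

\begin{proof}
Assume $\delta\le1/32$ and put $T=n\log(1/\delta)$. Each step below uses $O(T)$ directions, which are independent of the set it starts from. Each step fails with probability $O(\delta^4)$, so the total failure probability is at most $\delta^2$ if $\delta_0$ is small enough.

\emph{Step 1: the bulk.} Let $m=\lceil88T\rceil$. By Theorem \ref{thm:moment}, $\E H(A_m)\le\delta^{-2}e^{-m/n}\le\delta^{86}$. Outside an event of probability $\delta^4$ we thus have $H(A_m)\le\delta^{82}$. We condition on such an $A_m$.

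\emph{Step 2: the outer tail.} Let $A'=(1+\delta)^{-1}A_m$ and $\alpha=\delta^3$. On $A'$ we have $1+\alpha(\|x\|-1)\le1+\delta$. By \eqref{eq:Hcontrols},
\[
\Phi_\alpha^+(A')\le(1+\delta)^n\,v(A'\setminus B)=v\big(A_m\setminus(1+\delta)B\big)\le\delta^{81}.
\]
By Proposition \ref{prop:amplify}, outside an event of probability $C\delta^{75}$ we get $\Phi_{1/\alpha}^+((1+\delta)^{-1}A_k)\le1$. The integrand of $\Phi_{1/\alpha}^+$ exceeds $\delta^{-2n}$ outside $(1+\delta)B$. Hence
\[
v\big(A_k\setminus(1+\delta)^2B\big)\le(1+\delta)^n\delta^{2n}<\delta^n,
\]
which implies (a).

\emph{Step 3: thickening.} Let $Y=B\setminus(A_m+\delta B)$. By \eqref{eq:Hcontrols}, $v(Y)^2\le n\delta^{82}$. A second bound comes from the concentration argument of \cite{ABV}. Let $X=A_m\cap rB$ with $r^2=1+\delta^2/4$, so that $v(X)\ge\frac12$ by \eqref{eq:Hcontrols}. For $x\in X$ and $x'\in Y$,
\[
\Big\|\frac{x+x'}2\Big\|^2=\frac{\|x\|^2+\|x'\|^2}{2}-\frac{\|x-x'\|^2}{4}\le1-\frac{\delta^2}8.
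\]
The Brunn--Minkowski inequality gives $v(X)v(Y)\le(1-\delta^2/8)^n$, so $v(Y)\le2e^{-n\delta^2/8}$. Multiplying the two bounds yields $v(Y)^4\le4n\delta^{82}e^{-n\delta^2/4}$. Since $4\delta^3\le\delta^2/8$ and $ne^{-n\delta^2/8}\le8\delta^{-2}$, we conclude that
\begin{equation}\label{eq:Y}
e^{n\delta^3}v(Y)\le3\delta^{20}.
\end{equation}

If $0\notin S_\theta(A_m+\delta B)$, then the line $\R\theta$ misses the open set $A_m+\delta B$, so the segment $[-\theta,\theta]$ lies in $Y$. This has probability at most $v(Y)$. Outside that event, the open set
\[
U=S_{\theta_{m+1}}(A_m+\delta B)+\delta B
\]
contains $\delta B$. It also satisfies $v(B\setminus U)\le v(Y)$.

\emph{Step 4: the inner tail.} Now let $\alpha=\delta^5$ and $\eta=\max\{\delta^4,1/n\}$. Then
\begin{equation}\label{eq:eta}
e^{-\eta T}\le\delta,\qquad e^{2\eta T}\le\delta^{-2}e^{n\delta^3}.
\end{equation}
Let $U'$ be the image of $U$ under the next $\lceil22\cdot1200\,T\rceil$ symmetrizations. It contains the interior of $\delta B$, so $b_{U'}^-(s)=0$ for $s>T$. For $s\le T$ we have $(1+\alpha(e^{s/n}-1))^n\le(1+\delta^4)^n\le e^{\eta T}$. Therefore
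\[
\Phi_\alpha^-(U')\le e^{\eta T}\int_0^Tb_{U'}^-(s)\,ds\le e^{2\eta T}\,\Theta_\eta(U').
\]
Lemma \ref{lem:drift}, \eqref{eq:Y} and \eqref{eq:eta} give
\[
\E\,\Phi_\alpha^-(U')\le\delta^{-4}\big(e^{-20\eta T}+1200\,e^{2\eta T}v(Y)\big)\le C\delta^{14}.
\]
Let $U''$ be the image of $U'$ under the remaining symmetrizations up to time $k$. We apply Proposition \ref{prop:amplify} conditionally on $U'$. Outside an event of probability $C\delta^4$, it gives $\Phi_{1/\alpha}^-(U'')\le1$.

The integrand of $\Phi_{1/\alpha}^-$ exceeds $\delta^{-4n}$ on $(1-\delta)B$, so $v((1-\delta)B\setminus U'')<\delta^n$. Hence every ball of radius $\delta$ centered in $(1-2\delta)B$ meets $U''$. Using Lemma \ref{lem:basic}(2) at every step, we obtain
\[
(1-2\delta)B\subset U''+\delta B\subset(A+3\delta B)_k.\qedhere
\]
\end{proof}

\subsection{Exponential convergence for functions and compact sets}

\begin{theorem}[Main result]\label{thm:main}
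There are universal constants $c,C>0$ with the following property. Let $n\ge2$, and let $f:\R^n\to[0,\infty)$ be $L$-Lipschitz and supported in $RB$. Then the scheme \eqref{eq:scheme} satisfies
\[
\E\|f_k-f^*\|_\infty\le C\,RL\,e^{-ck/n},\qquad k\ge0.
\]
Moreover, $e^{ck/(2n)}\|f_k-f^*\|_\infty\to0$ a.s.\ as $k\to\infty$.
\end{theorem}

\begin{proof}
By scaling we may take $R=L=1$. Then $f_k$ and $f^*$ are $1$-Lipschitz with values in $[0,1]$. Let $C$ and $\delta_0$ be the constants of Proposition \ref{prop:level}, and put $\delta=e^{-k/(Cn)}$. If $\delta>\delta_0$, the error is at most $1\le\delta/\delta_0$. So assume $\delta\le\delta_0$.

For integers $0\le i\le1/\delta$, let $A^i=\{f>i\delta\}$ and $r_i=v(A^i)^{1/n}\le1$. Then $A^i_k=\{f_k>i\delta\}$ and $\{f^*>i\delta\}=\{\|x\|<r_i\}$. We apply Proposition \ref{prop:level} to $r_i^{-1}A^i$ for each $i$ with $r_i\ge\delta$. With probability at least $1-(1+1/\delta)\delta^2\ge1-2\delta$, we obtain for all these $i$ and all $x$:
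\begin{align}
x+\delta B\subset A^i_k\quad&\Longrightarrow\quad\|x\|<r_i+4\delta,\label{eq:up}\\
\|x\|\le r_i-2\delta\quad&\Longrightarrow\quad x\in(A^i+3\delta B)_k.\label{eq:low}
\end{align}
If $r_i<\delta$, neither hypothesis can hold, so the implications are valid for every $i$. We work on this event and fix $x$.

If $f_k(x)>\delta$, choose $i\ge0$ with $(i+1)\delta<f_k(x)\le(i+2)\delta$. Then $x+\delta B\subset A^i_k$. So $r_i>0$, and by \eqref{eq:up} the point $x$ is within distance $4\delta$ of $\{f^*>i\delta\}$. Thus $f^*(x)\ge(i-4)\delta\ge f_k(x)-6\delta$. The inequality $f^*(x)\geq f_k(x)-6\delta$ is trivial if $f_k(x)\le\delta$.

If $f^*(x)>5\delta$, choose $i\ge3$ with $(i+2)\delta<f^*(x)\le(i+3)\delta$. Then $x+2\delta B\subset\{f^*>i\delta\}$, so $\|x\|\le r_i-2\delta$. Since $A^i+3\delta B\subset A^{i-3}$, implication \eqref{eq:low} gives $f_k(x)>(i-3)\delta\ge f^*(x)-6\delta$. The inequality $f_k(x)\geq f^*(x)-6\delta$ is trivial if $f^*(x)\le5\delta$.

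Hence $\|f_k-f^*\|_\infty\le6\delta$ with probability at least $1-2\delta$, and so $\E\|f_k-f^*\|_\infty\le8\delta$. This proves the first claim. The second follows because $\sum_ke^{ck/(2n)}\|f_k-f^*\|_\infty$ has finite expectation.
\end{proof}

To pass to compact sets we apply Theorem \ref{thm:main} to distance functions, in the spirit of \cite{BF}. The required control of parallel sets comes from a preliminary round of $n$ symmetrizations, an effect discovered in \cite{BC}. For compact $K$ we write $K_k=\bar S_{\theta_k}\cdots\bar S_{\theta_1}K$ and $K\ominus Z=\{x:x+Z\subset K\}$.

\begin{corollary}\label{cor:compact}
Let $K\subset RB$ be compact with $v(K)=1$, and let $0<\eps\le\frac12$.
\begin{enumerate}
\item If $k\ge Cn\log(nR/\eps)$, then $(1-\eps)B\subset K_k$ with probability at least $1-\eps$.
\item If $k\ge Cn\log(nR^n/\eps)$, then $K_k\subset(1+\eps)B$ with probability at least $1-\eps$.
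\end{enumerate}
In particular, a.s.\ $(1-e^{-ck/n})B\subset K_k\subset(1+e^{-ck/n})B$ for all large $k$.
\end{corollary}

\begin{proof}
1. By Lemma \ref{lem:basic}(4), Theorem \ref{thm:moment} also holds for $\bar S_\theta$. So for some $m=O(n\log(nR/\eps))$ we have $v(K_m\cap B)\ge1-\eps/2$ with probability at least $1-\eps/3$. Let $K'\subset K_{m+n}\cap B$ be the image of $K_m\cap B$ under the next $n$ symmetrizations.

We apply Lemma \ref{lem:smooth} with radius $1$ and with $\eps/3$ in place of $\eps$, so that $\delta=\eps^2/(27n^5)$. Outside a further event of probability $\eps/3$, we get $v(K'\ominus\delta B)>1-\eps\geq(1-\eps)^n$. The function $f=\operatorname{dist}(\cdot,\R^n\setminus K')$ is $1$-Lipschitz, supported in $B$, and at least $\delta$ on $K'\ominus\delta B$. Hence $f^*\ge\delta$ on $(1-\eps)B$.

Let $\tilde f$ be the image of $f$ under the remaining $k-m-n$ symmetrizations. Then $\{\tilde f>0\}\subset K_k$. By Theorem \ref{thm:main} and Markov's inequality, $\|\tilde f-f^*\|_\infty<\delta$ outside an event of probability $\eps/3$. In that case $\tilde f>0$ on $(1-\eps)B$.

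2. We apply Lemma \ref{lem:smooth} to $K$ with $\eps/2$ in place of $\eps$, so that $\delta=\eps^2/(12n^5R^n)$. With probability at least $1-\eps/2$ we get $v(K_n+\delta B)\le1+\eps$. The function $f=\max\{\delta-\operatorname{dist}(\cdot,K_n),0\}$ is $1$-Lipschitz and supported in $2RB$, and on this event $f^*$ vanishes outside $(1+\eps)B$.

Let $\tilde f$ be the image of $f$ under the remaining $k-n$ symmetrizations. Lemma \ref{lem:basic}(4), applied to the sets $\{f>a\}$ with $0<a<\delta$, shows that $\tilde f\ge\delta$ on $K_k$. By Theorem \ref{thm:main}, $\|\tilde f-f^*\|_\infty<\delta$ outside an event of probability $\eps/2$. In that case $f^*>0$ on $K_k$, so $K_k\subset(1+\eps)B$.

The last statement follows from the Borel--Cantelli lemma, with $\eps=e^{-ck/n}$ and $c=1/(2C)$.
\end{proof}

The lower bounds come from translations, which also serve as the test case in \cite{LMW}.

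\begin{example}\label{ex:translation}
Symmetrizing a ball projects its center onto $\theta^\perp$. Starting from a center $z_0$, the centers satisfy $z_k=z_{k-1}-(z_{k-1}\cdot\theta_k)\theta_k$. Since $\sqrt{1-a}\ge1-a$ on $[0,1]$,
\[
\E\|z_k\|^2=\Big(1-\frac1n\Big)^k\|z_0\|^2,\qquad\E\|z_k\|\ge\Big(1-\frac1n\Big)^k\|z_0\|\ge e^{-2k/n}\|z_0\|.
\]
For $A=z_0+B$ we have $H(A_k)=\|z_k\|^2$, so the first inequality of Theorem \ref{thm:moment} is an equality. The Hausdorff distance from $z_k+B$ to $B$ is $\|z_k\|$, so its mean cannot decay faster than $e^{-2k/n}$.

Finally, let $\|z_0\|=R/2$ and $f(x)=L\max\{R/2-\|x-z_0\|,0\}$. Then $\|f_k-f^*\|_\infty=L\|z_k\|$, which gives the lower bound in Theorem \ref{thm:intro}.
\end{example}

\section{Conclusion}

We have viewed random Steiner symmetrization as a slicing-and-matching scheme and analyzed it by stochastic descent, following the plan of \cite{LMW}. This yields exponential convergence for Lipschitz functions, measurable sets and compact sets, with an exponent of the optimal order $1/n$, and answers the questions from \cite{BF} stated in the introduction.

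We have not determined the best constant $c$ in Theorem \ref{thm:main}, and we do not know whether $R^n$ can be replaced by $R$ in Corollary \ref{cor:compact}(2). Burchard and Fortier also ask whether random orthonormal frames or adapted directions do better. These comparisons are not treated here.

\appendix

\section{Key lemmas in the proof of Theorem \ref{thm:main}}\label{app:key}

Throughout this appendix we fix $A$ and a sign, and write $b$, $F$, $\Delta$, $\Phi_q$ for $b_A^\pm$, $F_A^\pm$, $\Delta_A^\pm$, $\Phi_q^\pm$.

\subsection{An auxiliary lemma}

Both key lemmas rest on a descent estimate in a thin spherical shell.

\begin{lemma}\label{lem:shell}
Let $J=[a,a+h]$ with $a\ge0$ and $0<h\le1$. Put
\[
m_1=\int_Jb(s)\,ds,\qquad m_2=\int_J2(s-a)\,b(s)\,ds.
\]
Then for every $V\in[0,n]$,
\[
\int_J\Delta(s)\,ds\ge\frac{e^{\pm a}}{100}\max\Big\{0,\ m_2-hm_1,\ \frac V{2n}\big(m_2-e^Vm_1^2\big)\Big\}.
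\]
\end{lemma}

\begin{proof}
The points $e^{\pm s/n}\xi$ with $s\in J$ form a shell $\Sigma=\{r_1\le\|x\|\le r_2\}$, where $r_2/r_1\le e^{1/n}$ and $r_1^n\ge e^{\pm a-1}$. Let $\rho(x)=n\log\min\{\max\{\|x\|,r_1\},r_2\}$. Symmetrization preserves volume, so $v(rB\setminus A)$ and $v(A\setminus rB)$ decrease by the same amount. For either sign, the layer-cake formula therefore gives
\begin{equation}\label{eq:rho}
\int_J\Delta(s)\,ds=\frac1{|B|}\,\E\Big[\int_A\rho\,dx-\int_{S_\theta A}\rho\,dx\Big].
\end{equation}

\emph{Step 1: one line.} Fix $\theta$ and $y\in\theta^\perp$. The function $w(t)=\rho(y+t\theta)$ is even, and nondecreasing for $t\geq0$. By Remark \ref{rem:maps}(2), this line contributes
\[
\int_{A_y}\big(w(|t|)-w(M_y(t))\big)\,dt
\]
to the bracket in \eqref{eq:rho}, and the integrand is nonnegative. If the line meets $\Sigma$, it does so in a set $\{t_1\le|t|\le t_2\}$ with $t_1\ge0$. On $(t_1,t_2)$ we have $w'(t)=nt/\|y+t\theta\|^2\ge nt/r_2^2$. For $t_1\le|t|\le t_2$ it follows that
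\[
w(|t|)-w(M_y(t))\ge\frac n{2r_2^2}\big(t^2-\max\{M_y(t),t_1\}^2\big)\ge\frac{n|t|}{2r_2^2}\min\{|t|-M_y(t),\,|t|-t_1\}.
\]
The set $N_t=\{t'\notin A_y:\ t_1\le|t'|<|t|\}$ has length at most twice this minimum, and $|t-t'|\le2|t|$ on $N_t$. Hence
\[
w(|t|)-w(M_y(t))\ge\frac n{8r_2^2}\int_{N_t}|t-t'|\,dt'.
\]
Let $\mathcal I$ be the set of pairs $(x,x')\in\Sigma\times\Sigma$ with $x\in A$, $x'\notin A$ and $\|x'\|<\|x\|$. Lemma \ref{lem:average} now yields
\begin{equation}\label{eq:pairs}
\int_J\Delta(s)\,ds\ge\frac1{4r_2^2|B|^2}\iint_{\mathcal I}\|x-x'\|^{2-n}\,dx\,dx'.
\end{equation}

\emph{Step 2: reduction to the sphere.} Write $x=r\xi$, $x'=r'\xi'$ and $\lambda=e^{-1/n}$. On $\mathcal I$ we have $\lambda\le r'/r\le1$, so
\[
\frac{\|x-x'\|^2}{rr'}=\frac r{r'}+\frac{r'}r-2\,\xi\cdot\xi'\le\frac1\lambda+\lambda-2\,\xi\cdot\xi'=\frac{\|\xi-\lambda\xi'\|^2}{\lambda}.
\]
Thus $\|x-x'\|^{2-n}\ge e^{-1/2}(rr')^{1-n/2}Q(\xi,\xi')$. In depth coordinates, $dx\,dx'/|B|^2$ has density $(rr')^n$, and
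\[
(rr')^{1+n/2}/r_2^2\ge r_1^n(r_1/r_2)^2\ge e^{\pm a-2}.
\]

Let $\chi_s(\xi)$ be the indicator of $e^{\pm s/n}\xi\in A\triangle B$. For either sign, $\mathcal I$ consists, up to a null set, of the pairs whose deeper point lies in $A\triangle B$ and whose other point does not. Put $g=\int_J\chi_s\,ds$. Since $Q$ is symmetric and $Q1=1$, estimate \eqref{eq:pairs} becomes
\[
\int_J\Delta(s)\,ds\ge\frac{e^{\pm a-5/2}}4\iint_{a<s'<s<a+h}\langle\chi_s,Q(1-\chi_{s'})\rangle\,ds'\,ds=\frac{e^{\pm a-5/2}}8\,\Gamma,
\]
where $\Gamma=m_2-\langle g,Qg\rangle\ge0$. Note that $e^{-5/2}/8>1/100$.

\emph{Step 3: bounds for $\Gamma$.} We have $0\le g\le h$ and $\|g\|_1=m_1$. Lemma \ref{lem:Q} gives $\langle g,Qg\rangle\le\|g\|_2^2\le hm_1$, so $\Gamma\ge m_2-hm_1$.

We also have $\|g\|_2^2=2\iint_{s'<s}\langle\chi_s,\chi_{s'}\rangle\,ds'\,ds\le m_2$. If $m_2>e^Vm_1^2$, then Lemma \ref{lem:Q} gives
\[
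\langle g,Qg\rangle\le m_2\,(m_1^2/m_2)^{\frac1{n-1}}\le m_2\,e^{-V/n}\le m_2\Big(1-\frac V{2n}\Big),
\]
so $\Gamma\ge\frac V{2n}m_2$. If $m_2\le e^Vm_1^2$, the last term in the maximum is nonpositive.
\end{proof}

\subsection{Proofs of the key lemmas}

\begin{proof}[Proof of Lemma \ref{lem:moving}]
\emph{Step 1: the weights.} For $q>0$ let
\[
\phi(s)=n\log\big(1+q(e^{s/n}-1)\big),\qquad\Lambda(s)=s+\phi(s).
\]
Both functions increase from $0$ to $\infty$. The derivative $\phi'=qe^{(s-\phi)/n}$ lies between $q$ and $1$, so $\Lambda'\le2+q$. Define
\[
(W,\psi,\beta)=(e^\phi,\Lambda,\phi')\ \text{ for the sign }+,\qquad(W,\psi,\beta)=(e^\Lambda,\phi,\Lambda')\ \text{ for the sign }-.
\]
In both cases $\Phi_q(A)=\Psi_W^\pm(A)=\int_0^\infty e^\psi b\,ds$ and $W'e^{\pm s}=\beta e^\psi$. Put
\[
G=\frac\beta{\Lambda'}\min\Big\{1,\frac{1+\psi}n\Big\}\le1,\qquad\mathcal G_q=\int_0^\infty Ge^\psi b\,ds.
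\]
Differentiation in $q$ gives $q\,\partial_q\psi=n\gamma$, where
\[
\gamma=1-e^{-\phi/n}=\phi'\,(1-e^{-s/n}).
\]
In particular $0\le\gamma\le1$, and $\gamma$ increases with $q$. We claim that
\begin{equation}\label{eq:gammaG}
\gamma\le2G.
\end{equation}
For the sign $-$, this follows from $\gamma\le\min\{1,\phi/n\}$. For the sign $+$, the two formulas for $\gamma$ give $\gamma\le\min\{1,\phi'\}\min\{1,\psi/n\}$, and $\min\{1,\phi'\}\le2\phi'/\Lambda'$.

\emph{Step 2: the decrease at fixed $q$.} We show that there are universal constants $c_1,C_1>0$ such that, whenever $\Phi_q(A)<\infty$,
\begin{equation}\label{eq:fixedq}
\Phi_q(A)-\E\Phi_q(S_\theta A)\ge\big(c_1-C_1(2+q)\Phi_q(A)\big)\,\mathcal G_q-\frac{C_1}nF(0).
\end{equation}
Let $a_j=\Lambda^{-1}(j/2)$ and $J_j=[a_j,a_{j+2}]$ for $j\ge0$. Across $J_j$, the increments of $s$ and of $\phi$ add up to $1$. Hence $J_j$ has length at most $1$, and each of the functions
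\[
e^{s},\quad e^\psi,\quad1+\psi,\quad\phi',\quad\Lambda',\quad\beta,\quad G
\]
varies on $J_j$ by at most a universal factor. A subscript $j$ on these functions denotes the value at $a_j$. In particular, $a_{j+1}-a_j\ge c/\Lambda'_j$.

Almost every $s$ lies in at most two of the intervals $J_j$. By \eqref{eq:drop}, the left side of \eqref{eq:fixedq} is therefore at least $c\sum_jD_j$, where
\[
D_j=\beta_je^{\psi_j\mp a_j}\int_{J_j}\Delta(s)\,ds.
\]
We apply Lemma \ref{lem:shell} to $J_j$ with $V=\min\{n,1+\psi_j\}$. Since $\beta_jV/n=G_j\Lambda'_j$, we get
\[
200\,D_j\ge G_j\Lambda'_je^{\psi_j}m_2-e\,\Lambda'_j\,\big(e^{\psi_j}m_1\big)\big(G_je^{\psi_j}m_1\big).
\]
For the first term we use $m_2\ge2(a_{j+1}-a_j)\int_{a_{j+1}}^{a_{j+2}}b\,ds$. For the second we use $\Lambda'_j\le2+q$ and $e^{\psi_j}m_1\le\Phi_q(A)$. This gives
\[
D_j\ge c\int_{a_{j+1}}^{a_{j+2}}Ge^\psi b\,ds-C(2+q)\Phi_q(A)\int_{J_j}Ge^\psi b\,ds.
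\]
When we sum over $j$, the first integrals cover $[a_1,\infty)$ and the second add up to at most $2\mathcal G_q$. On $[0,a_1]$ we have $s\le\frac12$, $\psi\le\frac12$ and $G\le2/n$, so $\int_0^{a_1}Ge^\psi b\,ds\le\frac CnF(0)$. This proves \eqref{eq:fixedq}.

\emph{Step 3: moving $q$.} Let $\tilde\psi$ and $\tilde\gamma$ correspond to $\tilde q=qe^{\kappa/n}$. Since $\gamma$ increases with $q$, we have $0\le\tilde\psi-\psi\le\kappa\tilde\gamma\le1$. Hence $\Phi_{\tilde q}(A)\le e\,\Phi_q(A)$. Using $1-e^{-z}\le z$ and \eqref{eq:gammaG}, we also get
\[
\Phi_{\tilde q}(A)-\Phi_q(A)\le\kappa\int_0^\infty\tilde\gamma\,e^{\tilde\psi}b\,ds\le2\kappa\,\mathcal G_{\tilde q}.
\]
By hypothesis, $(2+\tilde q)\Phi_{\tilde q}(A)\le e\kappa$. Applying \eqref{eq:fixedq} with $\tilde q$ therefore yields
\[
\E\Phi_{\tilde q}(S_\theta A)\le\Phi_q(A)+\big(2\kappa+eC_1\kappa-c_1\big)\,\mathcal G_{\tilde q}+\frac{C_1}nF(0).
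\]
It remains to choose $\kappa\in(0,1)$ with $(2+eC_1)\kappa\le c_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:drift}]
Take the sign $-$. Then $\Theta_\eta=\Psi_W^-$ with $W(s)=e^{(1-\eta)s}$. Since $\eta\le\frac12$,
\[
W'(s)\ge\frac12\int_{\max\{s-1,0\}}^se^{(1-\eta)a}\,da.
\]
We insert this into \eqref{eq:drop} and apply Lemma \ref{lem:shell} to each interval $[a,a+1]$, using the bound $m_2-m_1$:
\begin{align*}
\Theta_\eta(A)-\E\Theta_\eta(S_\theta A)&\ge\frac1{200}\int_0^\infty e^{-\eta a}\int_0^1(2z-1)\,b(a+z)\,dz\,da\\
&=\frac1{200}\int_0^\infty e^{-\eta s}\,b(s)\,p(\min\{s,1\})\,ds.
\end{align*}
Here, by integration by parts,
\[
p(s)=\int_0^s(2z-1)e^{\eta z}\,dz=(s^2-s)e^{\eta s}+\eta\int_0^s(z-z^2)e^{\eta z}\,dz.
\]
Thus $p(1)\ge\eta/6$, and $p\ge-\frac12\ge\eta/6-1$ on $[0,1]$. Since $\int_0^1b\,ds\le e\,v(B\setminus A)$, the expected decrease is at least $\frac\eta{1200}\Theta_\eta(A)-v(B\setminus A)$. The second claim follows by iteration, because $\Theta_\eta\le1/\eta$ and $v(B\setminus A_k)\le v(B\setminus A)$.
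\end{proof}

\section{Other technical details}\label{app:other}

Burchard and Chambers \cite{BC} proved that symmetrization in $n$ linearly independent directions turns every compact set into a set of finite perimeter. We need the following variant, with explicit dependence on $n$.

\begin{lemma}\label{lem:smooth}
Let $K\subset RB$ be compact with $R\ge1$. Let $0<\eps<1$ and $\delta=\eps^2/(3n^5R^n)$. With probability at least $1-\eps$,
\[
v(K_n+\delta B)\le v(K)+\eps\qquad\text{and}\qquad v(K_n\ominus\delta B)\ge v(K)-\eps.
\]
\end{lemma}

\begin{proof}
Let $\tau=\eps/(3n^3R^n)$, $Z_0=\{0\}$, and $Z_j=Z_{j-1}+[-\tau\theta_j,\tau\theta_j]$ for $1\le j\le n$. Then $Z_j\subset n\tau B$. Fix $j$, take fibers in the direction $\theta_j$, and let $P$ be the orthogonal projection onto $\theta_j^\perp$. Note that $PZ_j=PZ_{j-1}$.

Suppose that $x\in K_j$, $z\in Z_j$ and $P(x+z)=y$. Choose $z'\in Z_{j-1}$ with $Pz'=Pz$. The fiber of $K_{j-1}$ over $Px$ has length at least $2|x\cdot\theta_j|$, and translation by $z'$ moves it into the fiber of $K_{j-1}+Z_{j-1}$ over $y$. Since $|z\cdot\theta_j|\le n\tau$, we obtain
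\[
|(K_j+Z_j)_y|\le|(K_{j-1}+Z_{j-1})_y|+2n\tau.
\]
Next let $\ell=|(K_{j-1}\ominus Z_{j-1})_y|$. For every $z\in Z_j$, the fiber of $K_{j-1}$ over $y+Pz$ has length at least $\ell$. Hence $y+t\theta_j+Z_j\subset K_j$ whenever $|t|\le\ell/2-n\tau$, and so
\[
|(K_j\ominus Z_j)_y|\ge|(K_{j-1}\ominus Z_{j-1})_y|-2n\tau.
\]

Only points with $\|y\|\le R+n\tau$ have nonempty fibers. The unit ball of $\theta_j^\perp$ has volume at most $n|B|/2$, because $B$ contains a double cone over it. Also $(R+n\tau)^{n-1}\le2R^n$. Integrating over $y$ and summing over $j$, we find
\[
v(K_n+Z_n)\le v(K)+2n^3\tau R^n,\qquad v(K_n\ominus Z_n)\ge v(K)-2n^3\tau R^n,
\]
and $2n^3\tau R^n\le\eps$.

It remains to show that $\delta B\subset Z_n$ with probability at least $1-\eps$. Let $d_i$ be the distance from $\theta_i$ to the span of the other $n-1$ directions. It is distributed as the absolute value of one coordinate of a uniform unit vector, so $\mathbb P(d_i\le a)\le a\sqrt n$ for all $a>0$. Thus $\min_id_i\ge\eps/n^2$ with probability at least $1-\eps$. On this event, every $x=\sum_ia_i\theta_i$ in $\delta B$ satisfies $|a_i|\le\delta/d_i\le\tau$, and so lies in $Z_n$.
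\end{proof}

\end{document}
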